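# A higher Siegel–Weil formula over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a higher Siegel–Weil formula for unitary groups over an arbitrary CM extension of number fields. For every $r\ge 0$, it identifies the $r$-th central derivative of a non-singular Fourier coefficient of a Siegel Eisenstein series with the arithmetic degree of a special cycle with $r$ legs. The legs may lie at finite or real places, and any number of them may lie at the same place. With regular level structure the generating series of these degrees is automorphic. We deduce an inner product formula for central derivatives of standard $L$-functions in any analytic rank.

## 1. Introduction

Over a number field, the central value of a Siegel Eisenstein series counts Hermitian lattices. Its first derivative computes arithmetic degrees of special cycles on Shimura varieties [KR, Liu, GS, LZ].

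Over a function field every derivative has such a meaning. Feng–Yun–Zhang [FYZ] identified the $r$-th derivative of a non-singular coefficient with the degree of a cycle of shtukas with $r$ legs, and Feng–Howard–Mkrtchyan [FHM] treated corank one.

Here we prove a number field counterpart of the theorem of [FYZ], for all ranks and all $r$. A Shimura variety has only one leg, but a non-singular special cycle and its degree can be defined without an ambient moduli space. The main new point is how to put several legs at a real place.

### 1.1. The formula

Let $E/F$ be a CM extension with quadratic character $\eta$, and let $n\ge1$. Fix the following data.

- A unitary Hecke character $\chi$ of $E$ with $\chi|_{\mathbf A_F^\times}=\eta^n$.
- A finite, possibly empty, set $\Sigma$ of finite places of $F$. It must contain the places where $E/F$ or $\chi$ ramifies and the inert places above $2$.
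- For each $v\in\Sigma$, a locally constant compactly supported function $f_v$ on the set of non-singular matrices in $\mathrm{Herm}_n(F_v)$.

These determine a completed Siegel Eisenstein series $E^*(g,s)$ on $H_n=\mathrm U(n,n)$, defined in §5.1. It is spherical at finite places outside $\Sigma$, and uses the standard section of scalar weight $n$ at real places.

Let $T\in\mathrm{Herm}_n(F)$ be non-singular and let $\alpha\in\mathrm{GL}_n(\mathbf A_E)$. The element $\alpha$ specifies a metrized lattice in the Hermitian space $(E^n,T)$, with local Gram matrices $T_v=\alpha_v^*T\alpha_v$. For each $v\notin\Sigma$ we define a local special cycle $\mathcal Z_v^r$ with $r$ legs, and its arithmetic degree $\mathrm{Int}_{r,v}(T_v)$.

- At a finite place, $\mathcal Z^r_v$ classifies chains $\mathcal F_0\dashrightarrow\cdots\dashrightarrow\mathcal F_r={}^\tau\mathcal F_0$ of self-dual Witt vector lattices containing the given lattice. It carries a virtual $0$-cycle class, and $\mathrm{Int}_{r,v}=(\log q_v)^r\deg[\mathcal Z^r_v]^{\rm vir}$.
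- At a real place, $\mathcal Z^r_v$ classifies chains of $r$ sign changes that turn $T_v$ into a positive definite form. The legs move on the ray $(1,\infty)$, and the measure $du/u$ replaces $\log q_v$.

The global cycle $\widehat{\mathcal Z}^r(T,\alpha)$ is the disjoint union, over tuples $(v_1,\dots,v_r)$ of places outside $\Sigma$, of $\prod_{v\notin\Sigma}\mathcal Z_v^{r_v}$. Here $r_v=\#\{a:v_a=v\}$. Its arithmetic degree is

$$
\widehat{\deg}\,\widehat{\mathcal Z}^r(T,\alpha)=\prod_{v\in\Sigma}f_v(T_v)\cdot\sum_{(v_1,\dots,v_r)}\ \prod_{v\notin\Sigma}\mathrm{Int}_{r_v,v}(T_v).\tag{1.1}
$$

The sum has finitely many nonzero terms, and almost all factors in each product are $1$.

**Theorem 1.1.1 (Higher Siegel–Weil formula).** *For every non-singular $T$, every $\alpha$ and every $r\ge0$,*

$$
\frac{d^r}{ds^r}\Big|_{s=0}E^*_T(m(\alpha),s)=\widehat{\deg}\,\widehat{\mathcal Z}^r(T,\alpha)\cdot\mathbf q^T(\alpha),
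$$

*where $\mathbf q^T(\alpha)=\chi(\det\alpha)\,|\det\alpha|_E^{n/2}\prod_{v\mid\infty}e^{-2\pi\operatorname{tr}T_v}$.*

Lower derivatives are not assumed to vanish, and $T$ may have any signature at each real place.

**Theorem 1.1.2.** *Suppose $\Sigma\ne\emptyset$. For every $r\ge 0$ there is a unique automorphic form $Z^r$ on $H_n(\mathbf A_F)$ such that*

$$
Z^r(n(b)m(\alpha))=\sum_{\det T\neq0}\widehat{\deg}\,\widehat{\mathcal Z}^r(T,\alpha)\,\mathbf q^T(\alpha)\,\psi(\operatorname{tr}Tb).
$$

*It is the $r$-th derivative of $E^*(g,s)$ at $s=0$.*

**Remark 1.1.3.** For $r=0$, the degree (1.1) is a weighted count of self-dual lattices in a totally positive definite space. For $r=1$ it consists of the usual local terms, as one sees by comparing §5 with the known first derivative formulas. At an inert place, $\mathrm{Int}_{1,v}$ is $\log q_v^2$ times the Kudla–Rapoport intersection number [LZ]. At a real place it is the integral of the star product of Kudla's Green functions [Liu, GS].

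**Remark 1.1.4.** The result falls short of the function field theory in two ways. We construct no ambient space over a hypothetical $(\operatorname{Spec}\mathcal O_E)^r$, so the degree (1.1) is defined place by place and we obtain no classes in global Chow groups. We also do not interpret singular coefficients. These vanish when $\Sigma\neq\emptyset$.

### 1.2. Applications

Let $n=2m$, $\chi=1$ and $\Sigma\neq\emptyset$. Let $\iota:H_m\times H_m\to H_n$ be the doubling embedding. The Fourier coefficients of $Z^r\circ\iota$ are sums of the degrees (1.1) over all $T$ with prescribed diagonal blocks. Over function fields, such sums are intersection numbers of two special cycles of middle dimension. We therefore define the *inner product with $r$ legs* of two cusp forms on $H_m$ by

$$
\langle\varphi_1,\varphi_2\rangle_r=\iint_{[H_m]\times[H_m]}\overline{\varphi_1(g_1)}\,\varphi_2(g_2)\,Z^r(\iota(g_1,g_2))\,dg_1\,dg_2 .
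$$

**Corollary 1.2.1.** *Assume that $E/F$ is unramified at all finite places and split above $2$. Let $\pi$ be a tempered cuspidal representation of $H_m(\mathbf A_F)$ which is holomorphic of scalar weight $n$ at real places, a principal series at split places, and unramified at inert places. Let $\Sigma$ be a nonempty finite set of split places containing the ramification of $\pi$.*

*Then there are functions $f_v$, vectors $\varphi_1,\varphi_2\in\pi$, and a function $z(s)$, holomorphic and nonzero at $0$, such that*

$$
\langle\varphi_1,\varphi_2\rangle_r=\frac{d^r}{ds^r}\Big|_{s=0}\Big(z(s)\,L^\Sigma(s+\tfrac12,\pi)\Big)\qquad\text{for all }r\ge0 .
$$

*In particular, $\operatorname{ord}_{s=1/2}L(s,\pi)$ is the least $r$ with $\langle\varphi_1,\varphi_2\rangle_r\ne0$.*

Up to elementary factors, $z(s)$ is the product of the local doubling zeta integrals at $\Sigma$ and at infinity.

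### 1.3. Related results

The survey [BZ] describes the theory for $r\le1$.

Our treatment of finite places follows [FYZ]. The Hitchin fibers, their Hecke correspondences and the role of the group $(\mathbf Z/2)^d\rtimes\mathfrak S_d$ all come from that paper. Defining a virtual class as the trace of a cohomological correspondence is the sheaf–cycle correspondence of [FYZ3]. The formula for local densities that we use is from the appendix of [FHM], where it is also deduced from work of Hironaka [Hi].

Generation of the cohomology of Springer fibers by Chern classes, and the substitution $q\mapsto-q$, are classical in equal characteristic [HS]. For Springer theory over Witt vectors see also [NV]. We prove what we need directly.

The real Whittaker functions are Shimura's confluent hypergeometric functions [Sh]. Reducing functions of a Hermitian matrix to determinants is a standard technique [GR]. Test functions with regular support are used as in [LL].

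### 1.4. Outline of the strategy

We show that $\sum_r\mathrm{Int}_{r,v}\,s^r/r!$ is the normalized local Whittaker function at every $v\notin\Sigma$.

At a finite place, [FYZ] computes the Hecke operator by deforming a torsion sheaf to one with multiplicity-free support. We avoid this deformation. We embed the Hitchin fiber in a rationally smooth convolution variety, where the Hecke operator becomes a symmetrization of polynomials in Chern classes (§§2–3).

At a real place, the Whittaker function for $n=1$ satisfies a first order equation that relates $t$ to $-t$ and is *linear in $s$*. Iterating it produces one leg for each power of $s$. The function for general $n$ is obtained from a product of rank one functions by a differential operator *independent of $s$*. This operator supplies the multiplicities of the chains (§§4–5).

### 1.5. Notation and conventions

The Siegel parabolic $P\subset H_n$ consists of the elements $n(b)m(\alpha)$, and $w$ is the standard Weyl element. The additive character is $\psi=\psi_{\mathbf Q}\circ\operatorname{Tr}_{F/\mathbf Q}$, with $\psi_v(x)=e^{2\pi ix}$ at real places. Measures on $\mathrm{Herm}_n(F_v)$ are self-dual. At a finite place, $q_v$ is the residue cardinality and $\delta_v$ generates the different of $F_v$.

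In §§2–3, a variety is the perfection of a variety in characteristic $p$. Cohomology is geometric, with coefficients in $\mathbf Q_\ell$ for a prime $\ell\ne p$, and Tate twists are trivialized. We put $[d]=\{1,\dots,d\}$ and $\Delta(t)=\prod_{j<k}(t_k-t_j)$.

## 2. Geometry of lattice chains

Let $\mathcal O$ be the ring of integers of a $p$-adic field, with uniformizer $\varpi$ and residue field $k=\mathbf F_q$. For a perfect $k$-algebra $R$, let $\mathbb W(R)$ be its ring of $\mathcal O$-Witt vectors. In this section we work over $\bar k$. Lattices are taken in a fixed $n$-dimensional vector space over $\mathbb W(\bar k)[1/\varpi]$.

### 2.1. Convolution varieties

Fix a lattice $A$. For a tuple $\mathbf a=(a_1,\dots,a_m)$ of non-negative integers, let $\mathrm{Gr}_{\mathbf a}=\mathrm{Gr}_{\mathbf a}(A)$ classify chains

$$
A=M_0\subset M_1\subset\cdots\subset M_m,\qquad\operatorname{length}(M_j/M_{j-1})=a_j .
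$$

This is a projective variety [Z, BS]. The variety $\mathrm{Gr}_{(a)}$ is a Schubert variety, and its open orbit is the locus where $M_1/A$ is cyclic. In general $\mathrm{Gr}_{\mathbf a}$ is a tower of Zariski locally trivial fibrations with fibers $\mathrm{Gr}_{(a_j)}$. It is therefore irreducible.

**Lemma 2.1.1.** *The variety $\mathrm{Gr}_{\mathbf a}$ is rationally smooth, with Euler characteristic $\prod_j\binom{n+a_j-1}{a_j}$.*

*Proof.* It suffices to treat $\mathrm{Gr}_{(a)}$. Its Iwahori orbits are affine cells, indexed by the $\binom{n+a-1}{a}$ tuples of $n$ non-negative integers with sum $a$.

Normalize the intersection complex $\mathrm{IC}$ to be $\mathbf Q_\ell$ on the open orbit. Its cohomology sheaves lie in even degrees and are constant on each cell [Z, §2.1]. Hence $\dim H^*(\mathrm{IC})$ is the sum over the cells of the dimensions of the stalks.

By the geometric Satake equivalence [Z, Theorem 0.3], $H^*(\mathrm{IC})$ is the $a$-th symmetric power of the standard representation of $\mathrm{GL}_n$ or of its dual. Its dimension is thus the number of cells. Every stalk is nonzero in degree $0$, so every stalk has dimension one. Therefore $\mathbf Q_\ell\to\mathrm{IC}$ is an isomorphism. ∎

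### 2.2. Normalized traces

If $\mathbf b$ refines $\mathbf a$, the forgetful map $\pi:\mathrm{Gr}_{\mathbf b}\to\mathrm{Gr}_{\mathbf a}$ is an isomorphism over the dense open set where the quotients being refined are cyclic. By Lemma 2.1.1, $\operatorname{Hom}(R\pi_*\mathbf Q_\ell,\mathbf Q_\ell)$ is the top Borel–Moore homology group of $\mathrm{Gr}_{\mathbf b}$, which is a line. So there is a unique morphism

$$
\operatorname{tr}:R\pi_*\mathbf Q_\ell\to\mathbf Q_\ell
$$

that is the identity over this open set. We call it the *normalized trace*. It is a retraction of $\mathbf Q_\ell\to R\pi_*\mathbf Q_\ell$, and on cohomology it is adjoint to $\pi^*$ under Poincaré duality. By proper base change it restricts to any closed subvariety of $\mathrm{Gr}_{\mathbf a}$.

Let $d=\sum a_j$, and let $\mathfrak S_{\mathbf a}\subset\mathfrak S_d$ be the Young subgroup. On $\widetilde{\mathrm{Gr}}=\mathrm{Gr}_{(1^d)}$, let $\mathcal L_j=M_j/M_{j-1}$ and $x_j=c_1(\mathcal L_j)$. Put

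$$
\mathsf R=\mathbf Q_\ell[x_1,\dots,x_d]/(x_1^n,\dots,x_d^n).
$$

**Proposition 2.2.1.** *We have $H^*(\widetilde{\mathrm{Gr}})=\mathsf R$, and pullback identifies $H^*(\mathrm{Gr}_{\mathbf a})$ with $\mathsf R^{\mathfrak S_{\mathbf a}}$. The normalized trace $H^*(\mathrm{Gr}_{\mathbf b})\to H^*(\mathrm{Gr}_{\mathbf a})$ is averaging over $\mathfrak S_{\mathbf a}$.*

*Proof.* The exact sequences

$$
0\to\mathcal L_j\xrightarrow{\varpi}M_{j-1}/\varpi\to M_j/\varpi\to\mathcal L_j\to0
$$

show that each $M_j/\varpi$ has trivial Chern classes. The variety $\widetilde{\mathrm{Gr}}$ is the tower of projective bundles of the $M_{j-1}/\varpi$, so its cohomology is $\mathsf R$.

Pullback from $\mathrm{Gr}_{\mathbf a}$ is injective, since the trace is a retraction. Thus $H^*(\mathrm{Gr}_{\mathbf a})$ lies in even degrees. By Lemma 2.1.1 it has the same dimension as $\mathsf R^{\mathfrak S_{\mathbf a}}$. It remains to see that a class $f$ pulled back from $\mathrm{Gr}_{\mathbf a}$ is fixed by each transposition $(j,j+1)\in\mathfrak S_{\mathbf a}$.

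Write $f=f_0+(x_j-x_{j+1})f_1$, with $f_0$ and $f_1$ symmetric in $x_j,x_{j+1}$. Let $D$ be the zero locus of $\varpi:\mathcal L_{j+1}\to\mathcal L_j$. On $D$ the quotient $M_{j+1}/M_{j-1}$ is a vector bundle of rank two, and forgetting $M_j$ makes $D$ a $\mathbf P^1$-bundle over a variety $D'$.

The restrictions of $f,f_0,f_1$ to $D$ all come from $D'$. The projective bundle formula then gives $f_1|_D=0$. So $f_1$ comes from the compactly supported cohomology of the complement of $D$. The class $x_j-x_{j+1}$ vanishes on that complement, hence $(x_j-x_{j+1})f_1=0$ and $f=f_0$.

Finally, the Poincaré pairing on $\mathsf R$ extracts, up to a scalar, the coefficient of $\prod x_j^{n-1}$. It is $\mathfrak S_d$-invariant, so orthogonal projection onto invariants is averaging. ∎

### 2.3. Springer fibers

Let $B\supset A$ be a lattice such that $Q=B/A$ has length $d$. Let $\mathcal B_{\mathbf a}\subset\mathrm{Gr}_{\mathbf a}$ be the locus where the last lattice is $B$. Put $\mathcal B=\mathcal B_{(1^d)}$ and $\mathsf H=H^*(\mathcal B)$. The variety $\mathcal B$ classifies complete flags of submodules of $Q$.

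**Lemma 2.3.1.** *The restriction map $\mathsf R\to\mathsf H$ is surjective.*

*Proof.* We use induction on $d$. Let $\rho:\mathcal B\to\mathbf P=\mathbf P(Q[\varpi])$ record the line $l=M_1/A$. Its fiber over $l$ is the flag variety of $Q/l$. By induction, polynomials in $x_2,\dots,x_d$ define a surjection from a constant sheaf $\mathcal C^i$ onto $R^i\rho_*\mathbf Q_\ell$. In particular the latter vanishes for odd $i$. Let $\mathcal K^i$ be the kernel.

The isomorphism class of $Q/l$ depends only on the largest $m$ with $l\subset\varpi^mQ$. Pave $\mathbf P$ by affine cells, using a complete flag that refines the filtration $Q[\varpi]\cap\varpi^mQ$. On each cell, $\mathcal K^i$ is a constructible subsheaf of constant rank in a constant sheaf. It is therefore constant there, and so is $R^i\rho_*\mathbf Q_\ell$.

It follows that both sheaves have cohomology only in even degrees. So $H^*(\mathbf P,\mathcal C^i)\to H^*(\mathbf P,R^i\rho_*\mathbf Q_\ell)$ is surjective, and the Leray spectral sequence degenerates. Since $x_1$ generates $H^*(\mathbf P)$, the lemma follows. ∎

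**Proposition 2.3.2.** *The action of $\mathfrak S_d$ on $\mathsf R$ descends to $\mathsf H$. Pullback identifies $H^*(\mathcal B_{\mathbf a})$ with $\mathsf H^{\mathfrak S_{\mathbf a}}$, and the restricted normalized trace $H^*(\mathcal B_{\mathbf b})\to H^*(\mathcal B_{\mathbf a})$ is averaging over $\mathfrak S_{\mathbf a}$.*

*Proof.* Take $\pi:\widetilde{\mathrm{Gr}}\to\mathrm{Gr}_{\mathbf a}$. The operator $\pi^*\circ\operatorname{tr}$ acts compatibly on $\mathsf R$ and on $\mathsf H$. On $\mathsf R$ it is averaging over $\mathfrak S_{\mathbf a}$. On $\mathsf H$ it is a projector onto the injective image of $H^*(\mathcal B_{\mathbf a})$.

Taking $\mathfrak S_{\mathbf a}$ generated by one simple transposition shows that the kernel of $\mathsf R\to\mathsf H$ is $\mathfrak S_d$-stable. All the assertions now follow from Proposition 2.2.1 and Lemma 2.3.1. ∎

## 3. Legs at a finite place

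Fix a finite place $v\notin\Sigma$. Let $\mathcal O=\mathcal O_{F_v}$, $\mathcal O'=\mathcal O_E\otimes_{\mathcal O_F}\mathcal O$ and $\epsilon=\eta_v(\varpi)$. Let $L$ be the Hermitian $\mathcal O'$-lattice with Gram matrix $\delta_vT_v$. If $L$ is not integral, the spaces below are empty and $\mathrm{Int}_{r,v}=0$. So assume $L\subset L^\vee$, and let $d=\operatorname{val}\det(\delta_vT_v)$.

### 3.1. Special cycles

The *Hitchin fiber* $\mathcal M$ assigns to a perfect $k$-algebra $R$ the set of self-dual $\mathbb W(R)\otimes_{\mathcal O}\mathcal O'$-lattices $\mathcal F$ containing $L\otimes_{\mathcal O}\mathbb W(R)$.

The Hecke correspondence $\mathcal M\xleftarrow{h_0}\mathrm{Hk}\xrightarrow{h_1}\mathcal M$ classifies a *leg*, which is an $\mathcal O$-algebra map $x:\mathcal O'\to R$, together with lattices

$$
\mathcal F_0\supset\mathcal F^\flat\subset\mathcal F_1,\qquad\mathcal F_0,\mathcal F_1\in\mathcal M(R).
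$$

The two quotients must be invertible $R$-modules, on which $\mathcal O'$ acts through $x$ and through its conjugate $\bar x$ respectively.

Let $\mathrm{Hk}^r$ be the $r$-fold composite, with end maps $h_0$ and $h_r$. Let $\mathrm{Fr}:\mathcal F\mapsto{}^\tau\mathcal F$ be the $q$-Frobenius of $\mathcal M$. The *special cycle* $\mathcal Z^r_v\subset\mathrm{Hk}^r$ is the locus $\mathcal F_r={}^\tau\mathcal F_0$.

Over $\bar k$, choose one of the two maps $x_0:\mathcal O'\to\bar k$. Let $A\subset B$ be the $x_0$-components of $L\subset L^\vee$. Then $B/A$ has length $d$; let $\lambda$ be its Jordan type. A self-dual lattice has the form $M\oplus M^*$, where $M$ is its $x_0$-component and $M^*$ is the dual of $M$. It contains $L$ exactly when $A\subset M\subset B$. Thus

$$
\mathcal M_{\bar k}=\bigsqcup_{i=0}^d\mathcal B_{(i,d-i)} .
$$

The part of $\mathrm{Hk}_{\bar k}$ that $h_1$ maps to $\mathcal B_{(i,d-i)}$ has two pieces, one for each leg:

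$$
\mathcal B_{(i-1,1,d-i)}\quad(i>0),\qquad\mathcal B_{(i,1,d-i-1)}\quad(i<d).\tag{3.1}
$$

In particular all these spaces are projective.

### 3.2. The virtual class

On the first piece in (3.1), $h_1$ is a restriction of $\mathrm{Gr}_{(i-1,1)}(A)\to\mathrm{Gr}_{(i)}(A)$. We equip it with $i$ times the normalized trace. The factor $i$ is the multiplicity of the leg: generically $M/A$ is cyclic, so the leg ranges over a subscheme of length $i$ of the local arithmetic curve.

On the second piece we apply the same rule to $M^*$. There $h_1$ is a restriction of $\mathrm{Gr}_{(d-i-1,1)}(B^*)\to\mathrm{Gr}_{(d-i)}(B^*)$, and we take $d-i$ times the normalized trace.

By adjunction we obtain a cohomological correspondence $\mathfrak c:h_0^*\mathbf Q_\ell\to h_1^!\mathbf Q_\ell$, independent of $x_0$. Let $\Gamma_{\mathfrak c}$ be the induced endomorphism of $H^*(\mathcal M)$.

**Definition 3.2.1.** View the $r$-fold composite of $\mathfrak c$ as a cohomological correspondence on $(\mathrm{Fr}\circ h_0,h_r):\mathrm{Hk}^r\to\mathcal M\times\mathcal M$. The fixed locus is $\mathcal Z_v^r$. Let $[\mathcal Z^r_v]^{\rm vir}\in H_0(\mathcal Z^r_v)$ be the trace of this correspondence in the sense of [V, §1.2], and put

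$$
\mathrm{Int}_{r,v}(T_v)=(\log q)^r\deg[\mathcal Z^r_v]^{\rm vir}.
$$

The Lefschetz–Verdier formula for proper correspondences [V, §1.2] gives

$$
\deg[\mathcal Z^r_v]^{\rm vir}=\operatorname{Tr}\big(\Gamma_{\mathfrak c}^r\circ\mathrm{Fr}^*,H^*(\mathcal M)\big).\tag{3.2}
$$

If $d=0$, the degree is $1$ for $r=0$ and $0$ for $r>0$. This is why (1.1) is a finite sum.

### 3.3. Hecke and Frobenius actions

**Lemma 3.3.1.** *The two normalized traces used in §3.2 agree with the restrictions of the normalized traces of $\mathrm{Gr}_{(i-1,1,d-i)}(A)$ and $\mathrm{Gr}_{(i,1,d-i-1)}(A)$ over $\mathrm{Gr}_{(i,d-i)}(A)$.*

*Proof.* The first of these maps is a base change of $\mathrm{Gr}_{(i-1,1)}\to\mathrm{Gr}_{(i)}$. The claim for it follows from uniqueness of the normalized trace.

For the second, put $j=d-i$, $A'=\varpi^jA$ and $N=i+jn$. Consider

$$
\pi:\mathrm{Gr}_{(N,1,j-1)}(A')\to Y=\mathrm{Gr}_{(N,j)}(A').
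$$

The variety $Y$ contains $Y_1=\mathrm{Gr}_{(i,j)}(A)$. It also contains the variety $Y_2\cong\mathrm{Gr}_{(j)}(B^*)$ of all $M\subset B$ of colength $j$, since such an $M$ contains $\varpi^jB\supset A'$.

The two maps to be compared are the restrictions of $\pi$ to $Y_1$ and $Y_2$. The trace of $\pi$ is the identity wherever $M_2/M_1$ is cyclic, and this locus is dense in both $Y_1$ and $Y_2$. By uniqueness, it restricts to the normalized trace on each. Hence those traces agree on $Y_1\cap Y_2=\mathcal B_{(i,j)}$. ∎

By Proposition 2.3.2 we may identify $H^*(\mathcal M)$ with the space of $\mathfrak S_d$-equivariant functions

$$
\phi:\{\text{subsets of }[d]\}\to\mathsf H .
$$

The component of $\phi$ on $\mathcal B_{(i,d-i)}$ is $\phi([i])$.

**Proposition 3.3.2.** *We have $(\Gamma_{\mathfrak c}\phi)(I)=\sum_{a=1}^d\phi(I\,\triangle\,\{a\})$, where $\triangle$ denotes symmetric difference. If $\phi$ has cohomological degree $2m$, then*

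$$
(\mathrm{Fr}^*\phi)(I)=\begin{cases}q^m\,\phi(I)&\text{if }\epsilon=1,\\(-q)^m\,\phi([d]\smallsetminus I)&\text{if }\epsilon=-1.\end{cases}
$$

*Proof.* Let $e$ be averaging over $\mathfrak S_i\times\mathfrak S_{d-i}$. Lemma 3.3.1 and Proposition 2.3.2 give

$$
(\Gamma_{\mathfrak c}\phi)([i])=i\,e\,\phi([i-1])+(d-i)\,e\,\phi([i+1]).
$$

By equivariance, the first term is $\sum_{a\le i}\phi([i]\smallsetminus\{a\})$ and the second is $\sum_{a>i}\phi([i]\cup\{a\})$.

If $v$ is split, Frobenius sends $M$ to ${}^\tau M$. It lifts to $\mathcal B$ and multiplies each $x_j$ by $q$.

If $v$ is inert, Frobenius exchanges $x_0$ and $\bar x_0$, so it sends $M$ to ${}^\tau(M^*)$. It lifts to the self-map of $\mathcal B$ given by $M_j\mapsto{}^\tau(M_{d-j}^*)$. This map pulls $\mathcal L_j$ back to $\mathcal L_{d+1-j}^{-q}$. On $\mathsf H^{2m}$ it therefore acts as $(-q)^m$ times the order-reversing permutation. That permutation carries $[d-i]$ to the complement of $[i]$. ∎

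### 3.4. Calculation of the degree

Let $\mathrm{Sub}_{j,\lambda}$ be the polynomial whose value at $q'$ is the number of submodules of length $j$ in a module of type $\lambda$ over a discrete valuation ring with $q'$ residue classes. It exists by the theory of Hall polynomials [M, Chapter II].

**Theorem 3.4.1.** *For every $r\ge0$,*

$$
\deg[\mathcal Z^r_v]^{\rm vir}=\sum_{j=0}^d\epsilon^j\,\mathrm{Sub}_{j,\lambda}(\epsilon q)\,(d-2j)^r .
$$

*Proof.* The transform $\hat\phi(J)=\sum_I(-1)^{|I\cap J|}\phi(I)$ is a graded automorphism of $H^*(\mathcal M)$. It turns $\Gamma_{\mathfrak c}$ into multiplication by $d-2|J|$. It turns passage to the complement into multiplication by $(-1)^{|J|}$. So (3.2) equals

$$
\sum_j\epsilon^j(d-2j)^rP_j(\epsilon q),\qquad P_j(X)=\sum_m\dim H^{2m}(\mathcal B_{(j,d-j)})\,X^m .
$$

Now give $\mathcal B_{(j,d-j)}$ the $k$-structure coming from $\bigoplus_i\mathcal O/\varpi^{\lambda_i}$. As in the split case, its Frobenius acts on $H^{2m}$ by $q^m$. Counting points over $\mathbf F_{q^e}$ gives $P_j(q^e)=\mathrm{Sub}_{j,\lambda}(q^e)$ for all $e\ge1$. Hence $P_j=\mathrm{Sub}_{j,\lambda}$. ∎

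## 4. Legs at a real place

Fix a real place $v$ and put $S=T_v$. Let $t_1,\dots,t_n\in\mathbf R^\times$ be the eigenvalues of $4\pi S$. We call $S$ *regular* if they are distinct.

### 4.1. Special cycles

The counterpart of $B/A$ is $\mathbf C^n$, viewed as a module over $\mathbf C[S]$. The counterpart of the Hitchin fiber is its set of submodules. For an $S$-stable subspace $U$, let $S^U$ be the Hermitian form obtained from $S$ by reversing its sign on $U$.

**Definition 4.1.1.** A point of $\mathcal Z_v^r$ consists of

- legs $1<u_1<\dots<u_r$, together with one of the $r!$ labellings of them;
- $S$-stable subspaces $0=U_0,U_1,\dots,U_r$, such that one of $U_{a-1},U_a$ is a hyperplane in the other for each $a$, and $S^{U_r}$ is positive definite.

The *terminal form* of this point is

$$
S^+=S+\frac12\sum_{a=1}^ru_a\big(S^{U_a}-S^{U_{a-1}}\big).
$$

Suppose $S$ is regular. Each step adds or removes one eigenline, so a chain is a word $(j_1,\dots,j_r)\in[n]^r$. The final condition says that $j$ occurs an odd number of times exactly when $t_j<0$. If $j$ occurs in positions $a_1<a_2<\cdots$, the corresponding eigenvalue of $4\pi S^+$ is

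$$
t_j^+=\gamma_jt_j,\qquad\gamma_j=1-u_{a_1}+u_{a_2}-\cdots .
$$

We have $\gamma_j\ge1$ for an even number of occurrences and $\gamma_j<0$ for an odd number. Thus $S^+$ is positive definite.

The space of characteristic polynomials carries the Gaussian volume form $\omega=e^{-\sum t_j}\Delta(t)\prod dt_j/t_j$. Fix the word and the legs. The *multiplicity* of the point is the pullback of $\omega$ along $S\mapsto S^+$, divided by $\omega$. We integrate it over $\mathcal Z^r_v$.

**Definition 4.1.2.** For regular $S$, put

$$
\mathrm{Int}_{r,v}(S)=r!\sum_{(j_1,\dots,j_r)}\ \int_{1<u_1<\dots<u_r}\frac{\Delta(t^+)}{\Delta(t)}\,e^{-\sum_j(t_j^+-t_j)}\,\frac{du_1}{u_1}\cdots\frac{du_r}{u_r},\tag{4.1}
$$

where the sum is over the words just described. Theorem 4.3.1 shows that this converges and extends smoothly to all non-singular $S$. That extension is the definition in general.

**Remark 4.1.3.** The factor $\Delta(t^+)/\Delta(t)$ is forced, up to a constant, by compatibility with the action of $\mathrm{GL}_n(\mathbf C)$ on Gram matrices. On functions of the eigenvalues, the Casimir operator is $\Delta^{-1}\circ\sum_j(t_j\partial_{t_j}-\frac{n-1}2)^2\circ\Delta$, up to scaling and adding a constant [He, Chapter II, §3]. Dilations commute with each $t_j\partial_{t_j}$. So an operator $f(t)\mapsto\mu(t)f(\gamma t)$ commutes with the Casimir operator exactly when $\mu(t)\Delta(t)/\Delta(\gamma t)$ is locally constant.

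### 4.2. The rank one equation

Let $\theta=t\,\partial_t$. For $x\in\mathbf R$ put $z=\frac12-ix$, so that $\bar z=1-z$. For $m\ge1$ and $\operatorname{Re}s\gg0$, define

$$
g_m(t)=\int_{\mathbf R}e^{-itx}z^{-m-s}\,\bar z^{-s}\,dx .
$$

Under Fourier transform, $\theta-\frac t2$ corresponds to $i\partial_x\circ\bar z$, and $\theta+\frac t2$ corresponds to $-i\partial_x\circ z$. Differentiating gives

$$
(\theta-\tfrac t2)\,g_m=(m+2s-1)\,g_m-(m+s)\,g_{m+1},\tag{4.2}
$$

$$
(\theta+\tfrac t2)\,g_1(t)=s\,g_1(t)-s\,g_1(-t).\tag{4.3}
$$

Writing both powers as Gamma integrals shows that

$$
g_1(t)=\frac{2\pi|t|^se^{-t/2}}{\Gamma(1+s)}\,\kappa(t,s),\qquad\kappa(t,s)=\frac{|t|^{-s}}{\Gamma(s)}\int_{y>\max(0,-t)}e^{-y}(y+t)^sy^{s-1}\,dy .\tag{4.4}
$$

In terms of $\kappa$, equation (4.3) reads

$$
\theta\kappa(t,s)=-s\,e^t\,\kappa(-t,s).\tag{4.5}
$$

**Proposition 4.2.1.** *The function $\kappa$ is smooth in $t\neq0$ and extends holomorphically to $\operatorname{Re}s>-1$. Write $\kappa=\sum_r\kappa_r(t)s^r$. Then $\kappa_r(t)=0$ unless $(-1)^rt>0$, and in that case*

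$$
\kappa_r(t)=\int_{1<u_1<\dots<u_r}e^{t(u_1-u_2+u_3-\cdots)}\,\frac{du_1}{u_1}\cdots\frac{du_r}{u_r}.
$$

*Proof.* The continuation and smoothness follow from the formulas

$$
\kappa(t,s)=1+\frac1{\Gamma(s)}\int_0^\infty e^{-y}\big((1+y/t)^s-1\big)y^{s-1}\,dy\qquad(t>0),
$$

$$
\kappa(t,s)=\frac{e^t}{|t|\,\Gamma(s)}\int_0^\infty e^{-y}y^s(1+y/|t|)^{s-1}\,dy\qquad(t<0).
$$

Uniformly for $|s|\le\frac12$, they give $\kappa=1+O(1/t)$ for $t>0$ and $\kappa=O(e^t/|t|)$ for $t<0$. We may therefore integrate (4.5) along the ray from $t$ to infinity:

$$
\kappa(t,s)=\mathbf 1_{t>0}+s\int_1^\infty e^{ut}\,\kappa(-ut,s)\,\frac{du}u .
$$

The integral converges uniformly for $|s|\le\frac12$. Comparing Taylor coefficients gives

$$
\kappa_0=\mathbf 1_{t>0},\qquad\kappa_r(t)=\int_1^\infty e^{ut}\,\kappa_{r-1}(-ut)\,\frac{du}u .
$$

Now use induction on $r$ and rescale the inner variables by $u$. All integrands are non-negative, so Tonelli's theorem applies. ∎

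### 4.3. Calculation of the degree

Let $\theta_j=t_j\partial_{t_j}$, and define

$$
J(S,s)=\frac{e^{\sum t_j}}{\Delta(t)}\;\Delta(-\theta_1,\dots,-\theta_n)\prod_{j=1}^ne^{-t_j}\kappa(t_j,s).\tag{4.6}
$$

Applying $\Delta(-\theta)$ to the product gives a smooth alternating function on $(\mathbf R^\times)^n$. So $J$ extends smoothly to all non-singular $S$, and it is holomorphic for $\operatorname{Re}s>-1$.

**Theorem 4.3.1.** *For regular $S$, the integrals in (4.1) converge absolutely, and*

$$
J(S,s)=\sum_{r\ge0}\mathrm{Int}_{r,v}(S)\,\frac{s^r}{r!}\qquad(|s|<1).
$$

*Proof.* Multiply the expansions of Proposition 4.2.1 for $t_1,\dots,t_n$. Decompose each product of simplices according to the relative order of its variables. These orders are recorded by words, and the parity condition in Proposition 4.2.1 is the one in §4.1. So the coefficient of $s^r$ in $\prod_je^{-t_j}\kappa(t_j,s)$ is

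$$
\sum_{(j_1,\dots,j_r)}\int_{1<u_1<\dots<u_r}e^{-\sum_j\gamma_jt_j}\prod_a\frac{du_a}{u_a}.
$$

Each $\gamma_jt_j$ is positive. Hence any $\theta$-derivative of the integrand is bounded by a constant times $e^{-\sum\gamma_jt_j/2}$. This bound is integrable, by the same formula at $t/2$. We may thus differentiate under the integral sign.

We have $(-\theta)^ke^{-\gamma t}=p_k(\gamma t)\,e^{-\gamma t}$, where $p_k$ is a monic polynomial of degree $k$ independent of $\gamma$. Therefore

$$
\Delta(-\theta)\,e^{-\sum\gamma_jt_j}=\det\big[p_{k-1}(t_j^+)\big]_{j,k}\;e^{-\sum t_j^+}=\Delta(t^+)\,e^{-\sum t_j^+}.
$$

Multiplying by $e^{\sum t_j}/\Delta(t)$ gives the integrand of (4.1). ∎

## 5. Eisenstein series and Whittaker functions

### 5.1. The Eisenstein series

Let $I(s,\chi)$ be induced, without normalization, from the character $\chi(\det\alpha)|\det\alpha|_E^{s+n/2}$ of $P(\mathbf A_F)$. We choose a section $\Phi=\otimes\Phi_v$ and normalizing factors $c_v(s)$ as follows.

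- For finite $v\notin\Sigma$, take the spherical section with $\Phi_v(1,s)=1$, and
$$c_v(s)=|\delta_v|_v^{-ns-n^2/2}\prod_{i=1}^nL_v(2s+i,\eta^i).$$
- For $v\in\Sigma$, take $c_v=1$ and the section supported on the big cell with
$$\Phi_v(wn(b),s)=\int|\det S|_v^s\,f_v(S)\,\psi_v(\operatorname{tr}bS)\,dS .$$
This is a Laurent polynomial in $q_v^s$ whose coefficients are compactly supported in $b$.
- For real $v$, take the standard section attached to the Gaussian on the positive definite space of dimension $n$. Up to a nonzero constant, $\Phi_v(wn(b),s)=\det(1-ib)^{-n-s}\det(1+ib)^{-s}$. Put
$$c_v(s)=C\,\pi^{-ns}\prod_{m=1}^n\Gamma(s+m),$$
with the constant $C$ of Proposition 5.3.1.

Define

$$
E^*(g,s)=\prod_vc_v(s)\cdot\sum_{\gamma\in P(F)\backslash H_n(F)}\Phi(\gamma g,s).
$$

This continues meromorphically in $s$. The local Whittaker functions are

$$
W_{S,v}(g,s)=\int\Phi_v(wn(b)g,s)\,\psi_v(-\operatorname{tr}Sb)\,db .
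$$

For non-singular $S$, put $W_v^*(S,s)=c_v(s)\,|\det S|_v^{-s}\,W_{S,v}(1,s)$. At $v\in\Sigma$, Fourier inversion gives $W^*_v(S,s)=f_v(S)$, and $W_{S,v}(1,s)=0$ for singular $S$.

### 5.2. Finite places

**Proposition 5.2.1.** *For finite $v\notin\Sigma$,*

$$
W_v^*(T_v,s)=\sum_{r\ge0}\mathrm{Int}_{r,v}(T_v)\,\frac{s^r}{r!}.
$$

*Proof.* Use the notation of §3. Both sides vanish if $L$ is not integral. Otherwise we claim that

$$
|\delta_v|_v^{-n^2/2}\prod_{i=1}^nL_v(2s+i,\eta^i)\cdot W_{T_v,v}(1,s)=\sum_{j=0}^d\epsilon^j\,\mathrm{Sub}_{j,\lambda}(\epsilon q)\,q^{-2js}.\tag{5.1}
$$

Rescaling $\psi_v$ reduces this to the case $\delta_v=1$.

If $v$ is inert, its residue characteristic is odd. The left side is then the normalized local density polynomial $\mathrm{Den}(L,X)$ of [LZ, §3] at $X=q^{-2s}$. The identity $\mathrm{Den}(L,X)=\sum_j(-1)^j\mathrm{Sub}_{j,\lambda}(-q)X^j$ over $p$-adic fields is [FHM, Proposition A.5.1].

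If $v$ is split, then $\mathrm{Herm}_n(F_v)=M_n(F_v)$ and $\Phi_v(wn(b),s)=\nu(b)^{-2s-n}$. Here $\nu(b)$ is the index in $\mathcal O^n$ of the lattice of integral row vectors $y$ with $yb$ integral. Let $D$ run over non-singular integral matrices modulo left multiplication by $\mathrm{GL}_n(\mathcal O)$. Counting sublattices gives

$$
\prod_{i=1}^n\zeta_v(2s+i)\cdot\nu(b)^{-2s-n}=\sum_D|\det D|_v^{2s+n}\,\mathbf 1_{M_n(\mathcal O)}(Db).
$$

The Fourier transform of the right side at $T_v$ is the sum of $|\det D|_v^{2s}$ over those $D$ with $T_vD^{-1}$ integral. These $D$ correspond to submodules of the cokernel of $T_v$, which proves (5.1).

By (5.1), we have $W^*_v(T_v,s)=\sum_j\epsilon^j\,\mathrm{Sub}_{j,\lambda}(\epsilon q)\,q^{(d-2j)s}$. Now apply Theorem 3.4.1. ∎

### 5.3. Real places

**Proposition 5.3.1.** *Let $v$ be real. There is a constant $C\ne0$, independent of $S$ and $s$, for which*

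$$
W_v^*(S,s)=e^{-2\pi\operatorname{tr}S}\sum_{r\ge0}\mathrm{Int}_{r,v}(S)\,\frac{s^r}{r!}
$$

*for every non-singular $S$ and $|s|<1$.*

*Proof.* By Theorem 4.3.1 it suffices to prove $W_v^*(S,s)=e^{-2\pi\operatorname{tr}S}J(S,s)$. By continuity and analytic continuation we may take $S$ regular and $\operatorname{Re}s\gg0$. Write $\doteq$ for equality up to a nonzero constant independent of $S$ and $s$.

Substituting $b=2X$ gives

$$
W_{S,v}(1,s)\doteq4^{-ns}\int e^{-i\operatorname{tr}(4\pi SX)}\det(\tfrac12-iX)^{-n-s}\det(\tfrac12+iX)^{-s}\,dX .
$$

We apply Weyl's integration formula and Harish-Chandra's formula [HC],

$$
\int_{\mathrm U(n)}e^{-i\operatorname{tr}(t\,kxk^{-1})}\,dk\doteq\frac{\det[e^{-it_jx_l}]}{\Delta(t)\Delta(x)},
$$

where $t$ and $x$ are diagonal. The matrix integral becomes, up to a constant,

$$
\Delta(t)^{-1}\det\Big[\int_{\mathbf R}e^{-it_jx}\,x^{l-1}z^{-n-s}\,\bar z^{-s}\,dx\Big]_{j,l}\doteq\Delta(t)^{-1}\det\big[g_m(t_j)\big]_{j,m}.
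$$

In the last step we replaced the powers of $x$ by the powers of $z=\frac12-ix$.

Put $h_m=|t|^{-s}e^{-t/2}g_m$. Then (4.2) reads $(m+s)h_{m+1}=(m+s-1-\theta)h_m$. Together with (4.4), this gives

$$
\Gamma(m+s)\,h_m=2\pi\prod_{l=1}^{m-1}(l+s-1-\theta)\,\big(e^{-t}\kappa\big).
$$

The operator on the right is monic of degree $m-1$ in $-\theta$. Column operations remove its lower order terms, so

$$
\det[h_m(t_j)]\doteq\prod_{m=1}^n\Gamma(m+s)^{-1}\cdot\Delta(-\theta)\prod_je^{-t_j}\kappa(t_j,s).
$$

Finally, $\prod|t_j|^s=(4\pi)^{ns}|\det S|^s$ and $\frac12\sum t_j=2\pi\operatorname{tr}S$. Comparing with (4.6), we obtain

$$
W_{S,v}(1,s)\doteq\frac{\pi^{ns}\,|\det S|^s}{\prod_{m=1}^n\Gamma(m+s)}\;e^{-2\pi\operatorname{tr}S}\,J(S,s).\qquad∎
$$

## 6. The main results

### 6.1. The higher Siegel–Weil formula

*Proof of Theorem 1.1.1.* For non-singular $T$ and $\operatorname{Re}s\gg0$, unfolding gives

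$$
E_T^*(m(\alpha),s)=\prod_vc_v(s)\,W_{T,v}(m(\alpha_v),s).
$$

A change of variables gives

$$
W_{T,v}(m(\alpha_v),s)=\chi_v(\det\alpha_v)\,|\det\alpha_v|_E^{n/2-s}\,W_{T_v,v}(1,s).
$$

The product formula for $\det T$ says that $\prod_v|\det T_v|_v=|\det\alpha|_E$. Hence

$$
E^*_T(m(\alpha),s)=\chi(\det\alpha)\,|\det\alpha|_E^{n/2}\prod_vW^*_v(T_v,s).
$$

Almost all factors equal $1$, so this identity continues to $s=0$. Propositions 5.2.1 and 5.3.1 turn it into

$$
E^*_T(m(\alpha),s)=\mathbf q^T(\alpha)\prod_{v\in\Sigma}f_v(T_v)\prod_{v\notin\Sigma}\Big(\sum_{r\ge0}\mathrm{Int}_{r,v}(T_v)\frac{s^r}{r!}\Big).
$$

Differentiate $r$ times at $0$. The Leibniz rule assigns each of the $r$ derivatives to a place, and the resulting sum is (1.1). ∎

*Proof of Theorem 1.1.2.* Choose $v\in\Sigma$, and let $g\in P(\mathbf A_F)$. Since $\Phi_v$ is supported on the big cell, only the cosets of the elements $wn(b)$ contribute to $E^*(g,s)$. So for $\operatorname{Re}s\gg0$ every Fourier coefficient, singular or not, is a product of local Whittaker functions. For singular $T$ the factor at $v$ vanishes. Thus the singular coefficients vanish on $P(\mathbf A_F)$ for all $s$.

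The variety $H_n/P$ is projective and rational. By weak approximation, $H_n(F)P(\mathbf A_F)$ is dense in $H_n(\mathbf A_F)$. An automorphic form is therefore determined by its restriction to $P(\mathbf A_F)$, which proves uniqueness.

We have seen that all Fourier coefficients of $E^*$ on $P(\mathbf A_F)$ are holomorphic at $0$. If $E^*$ had a pole there, its leading Laurent coefficient would be a nonzero automorphic form vanishing on $P(\mathbf A_F)$. So $E^*$ is holomorphic at $0$. Its $r$-th derivative is an automorphic form, and Theorem 1.1.1 gives the stated Fourier expansion. ∎

### 6.2. The inner product formula

*Proof of Corollary 1.2.1.* Our hypotheses imply [LL, Assumption 1.3]. We use the following facts about the doubling method from [LL, §3].

1. For factorizable data, the integral of $\overline{\varphi_1}\otimes\varphi_2$ against the pullback of the uncompleted Eisenstein series is a product of local zeta integrals. For unramified data the local factor is $L(s+\frac12,\pi_v)/\prod_{i=1}^nL_v(2s+i,\eta^i)$.
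2. For tempered $\pi_v$ and a holomorphic section, the local zeta integral is holomorphic at $s=0$.
3. At a real place, its value at $0$ is nonzero for lowest weight vectors and the Gaussian section.
4. At a split place, its value at $0$ is nonzero for suitable vectors and the Siegel–Weil section of some Schwartz function $\phi_v$ supported on tuples with non-singular Gram matrix [LL, Proposition 3.13].

For $v\in\Sigma$, let $f_v$ be the pushforward of $\phi_v$ under the Gram matrix map. This map is submersive on the support of $\phi_v$. So $f_v$ is locally constant and compactly supported on non-singular matrices.

Up to a nonzero constant, the Siegel–Weil section of $\phi_v$ takes the value $\int f_v(S)\psi_v(\operatorname{tr}bS)\,dS$ at $wn(b)$. It is thus a nonzero multiple of $\Phi_v(\cdot,0)$ on the big cell, and hence everywhere.

Choose $\varphi_1$ and $\varphi_2$ as in (3) at real places, as in (4) at $\Sigma$, and spherical elsewhere. By (1),

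$$
\iint\overline{\varphi_1(g_1)}\,\varphi_2(g_2)\,E^*(\iota(g_1,g_2),s)\,dg_1\,dg_2=z(s)\,L^\Sigma(s+\tfrac12,\pi).
$$

Here $z(s)$ is the product of the zeta integrals at $\Sigma$ and infinity, the real factors $c_v(s)$, and the powers of the $|\delta_v|_v$. By (2), (3) and (4), it is holomorphic and nonzero at $0$.

Cusp forms decay rapidly, so we may differentiate under the integral sign and apply Theorem 1.1.2. The last assertion follows because the local $L$-factors of a tempered representation are finite and nonzero at $\frac12$. ∎
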